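\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
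\newcommand{\cS}{\mathcal{S}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pD}{{}^pD}

\begin{document}

\title{Betti numbers of higher rank double ramification loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rational cohomology of double ramification loci of every genus and rank, and of strata of meromorphic $k$-differentials. When the ramification data are large and generic, asymptotically all of it lies in the middle degree, so the orbifold Euler characteristic measures a single cohomology group. We deduce this from a generic vanishing theorem for perverse sheaves on powers of the universal abelian variety. The proof cuts the locus into plaques of the Betti foliation and compares it with its finite covers.
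\end{abstract}

\maketitle

\section*{Introduction}

\noindent Let $g\geqslant 1$, and let $A$ be an $r\times n$ integer matrix of rank $r\geqslant1$ whose rows sum to zero. Asking each row to be the divisor of a rational function defines the higher-rank double ramification locus:
\[ \DR^r_{g,n}(A)=\{(C,p_1,\ldots,p_n) : \OO_C(\Sigma_i a_ip_i)\cong\OO_C \text{ for every row $a$ of $A$}\}\subseteq\cM_{g,n}. \]
Replacing $\OO_C$ by powers of $\omega_C$ gives twisted loci, which for $r=1$ are the projectivised strata of $k$-differentials.

Battistella and Nabijou \cite{BN} computed the orbifold Euler characteristics of these spaces in genus one. Costantini, Giacchetto, M\"oller, Sauvaget and Schmitt \cite{CGMSS} have since treated rank one in every genus. The numbers obtained are large, so there is a great deal of cohomology. An Euler characteristic does not tell us in which degrees this cohomology lies, or how much of it cancels. We answer both questions for large generic $A$, in every genus and every rank.

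\subsection{Results} We treat two cases in parallel, according to the lattice $L\subseteq\Z^n$ in which the rows of $A$ are taken:
\begin{itemize}
\item the \textbf{untwisted} case, where $n\geqslant2$ and $L=\{a:\Sigma_i a_i=0\}$;
\item the \textbf{twisted} case, where $g\geqslant 2$, $n\geqslant1$ and $L=\{a:\Sigma_i a_i\in(2g-2)\Z\}$.
\end{itemize}
For $a\in L$ put $\cL_a=\OO_C(\Sigma_ia_ip_i)\otimes\omega_C^{-k}$, where $k=0$ in the first case and $k=\Sigma_i a_i/(2g-2)$ in the second. In both cases $\DR^r_{g,n}(A)$ is the locus where $\cL_a$ is trivial for every row $a$. It may be singular, and may have components of excess dimension. We write
\[ d=3g-3+n-rg,\qquad \vol(A)=\det(AA^{T})^g, \]
so that $d$ is its expected dimension.

To measure genericity, let $\mu(A)$ be the least length of a vector which is either
\begin{enumerate}
\item a nonzero integer combination of the rows of $A$; or
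\item a solution $c\in\Z^n$ of $Ac=0$ which is not orthogonal to $L$.
\end{enumerate}
For a single row, $\mu(a)$ is large when $a$ is long and its entries satisfy no short linear relation other than those holding on all of $L$. Finally, set
\[ \eps(A)=\frac{1}{\log\log(16+\mu(A))}. \]

\begin{customthm}{X}\label{thmX} With implied constants depending only on $g$ and $n$, we have
\begin{align*}
b_i(\DR^r_{g,n}(A))&=O\big(\eps(A)\vol(A)\big)\qquad\text{for } i\neq d,\\
b_d(\DR^r_{g,n}(A))&=(-1)^d\chi_\orb(\DR^r_{g,n}(A))+O\big(\eps(A)\vol(A)\big).
\end{align*}
\end{customthm}

This is proved in Section~\ref{sec:DR}. In Section~\ref{sec:middle} we show that the middle Betti number dominates the error.

\begin{customthm}{Y}\label{thmY} Suppose $d\geqslant0$. There is a dense Zariski open subset $\Omega$ of the Grassmannian of $r$-planes in $L\otimes\R$ with the following property. For each compact $\Omega_0\subseteq\Omega$ there are $c,c'>0$ such that
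\[ c\vol(A)\leqslant b_d(\DR^r_{g,n}(A))\leqslant c'\vol(A) \]
whenever the row space of $A$ lies in $\Omega_0$ and $\mu(A)$ is sufficiently large. If $r=1$ or $g=1$, then $\Omega$ is the whole Grassmannian.
\end{customthm}

Thus for almost every $A$, almost all of the cohomology lies in degree $d$ (Corollary~\ref{cor:density}). In rank one this holds along any sequence with $\mu(a)\to\infty$. In particular, for fixed $g$, $n\geqslant2$ and $k$, it holds for almost every stratum of meromorphic $k$-differentials.

Formulae for Euler characteristics now become asymptotic formulae for Betti numbers. In the untwisted case we obtain, as $\mu\to\infty$ (Proposition~\ref{prop:explicit}):
\begin{align}
b_{2g-3+n}(\DR_{g,n}(a))&\sim(2g-3+n)!\;[t^{2g}]\prod_{i=1}^n\frac{\sinh(a_it/2)}{a_it/2},\label{eq:rankone}\\
b_{n-r}(\DR^r_{1,n}(A))&\sim\frac{(n-1)!}{12\,(r+1)!}\det(AA^T).\label{eq:genusone}
\end{align}
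For instance, the fourfold $\DR_{2,3}(a_1,a_2,a_3)$ has $b_4\sim(a_1^2+a_2^2+a_3^2)^2/60$, and its other Betti numbers are of smaller order.

\begin{remark} Some genericity is needed. The surface $\DR_{1,3}(N,-N,0)$ is a fibre bundle over $\DR_{1,2}(N,-N)$ with connected fibres. By \eqref{eq:genusone} its first Betti number is at least $(1+o(1))N^2/12$, although $d=2$. Here $\mu=1$. Note also that the genus is fixed throughout, so we learn nothing about the finitely many strata of holomorphic abelian differentials. We do not expect the rate $\eps(A)$ to be optimal.
\end{remark}

\subsection{Proof strategy} Let $\cA$ be the universal principally polarised abelian variety of dimension $g$ with level-$3$ structure, and let $\cK=\cA^m$ be its fibre power. An $r\times m$ integer matrix $A$ gives a homomorphism $\cA^m\to\cA^r$. For a morphism $f\colon X\to\cK$ we write
\[ X_A=f^{-1}(\ker A). \]
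Up to level structure, double ramification loci are of this form with $m=\rk L$. We call a point $(J;x_1,\ldots,x_m)$ of $\cK$ \textbf{degenerate} if the $x_i$ lie in a common proper algebraic subgroup of $J$. In the following statement $A$ has rank $r$, and $\mu(A)$ is defined using the lattice $\Z^m$.

\begin{customthm}{Z}\label{thmZ} Let $f\colon X\to\cK$ be quasi-finite, and let $\cF$ be a perverse sheaf of $\Q$-vector spaces on $X$. Then the estimate
\[ \dim H^i(X_A,\cF)=O\big(\eps(A)\vol(A)\big), \]
with implied constant independent of $A$, holds:
\begin{enumerate}
\item for $i<-rg$;
\item for $i>-rg$, provided $f$ is affine over the complement of a Zariski closed set of degenerate points.
\end{enumerate}
\end{customthm}

The proof has three steps. In Section~\ref{sec:plaques} we cover $X_A$ by $O(\vol(A))$ plaques of the Betti foliation. By o-minimality these have bounded complexity, even at the cusps and the singular points, and few of them meet the loci of excess dimension.

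In Section~\ref{sec:covers} we assemble the plaques into a cochain complex with bounded integer differentials. When $\mu(A)$ is large, at most plaques every short loop is trivial in $\pi_1(\cK)$. A spectral argument then bounds the Betti numbers of $X_A$ by the normalised Betti numbers of \emph{any} finite cover pulled back from $\cK$. The error does not depend on the cover.

We may therefore choose the cover after choosing $A$. In Section~\ref{sec:vanishing} we take it deep enough for known vanishing theorems to apply, both along the fibres of $\cK$ and on the base.

\subsection{Topology of strata} The survey \cite{CY} describes what is known. Euler characteristics of strata of abelian differentials were expressed as intersection numbers in \cite{CMZ}. Meromorphic strata of abelian differentials are affine \cite{Che}, so their cohomology vanishes above the middle degree; for them the content of Theorem~\ref{thmX} lies below it. When there are many simple zeros, low-degree cohomology is governed by the stability results of Tosteson \cite{Tos} and Chen--Larson \cite{CL}. This is far from our regime, since repeated orders keep $\mu(a)$ bounded. Devkota and Grushevsky \cite{DG} construct non-tautological classes on compactified strata, and nonzero classes on some open strata in genus one. We know of no earlier result locating the bulk of the cohomology in arbitrary genus, even for $r=1$.

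\subsection{Towers of covers} Concentration in the middle degree is familiar for towers of covers of a fixed space, following Gromov \cite{Gro}; see \cite{Ara} for perverse sheaves. The varieties $X_A$ do not form a tower, and much of our work consists of reducing to one. The vanishing theorems we then use are due to Kr\"amer--Weissauer \cite{KW} and to Reinecke \cite{Rei}, the latter building on \cite{Sch,PiS}.

Several other ideas are borrowed. The spectral argument is L\"uck's \cite{Luc}, in a finite form similar to Elek's \cite{Ele}. Iterated covers by contractible sets are used in real algebraic geometry by Basu \cite{Bas}. Betti coordinates are a standard tool for studying torsion points \cite{ACZ,Gao}, and in rank one the corresponding foliations of $\cM_{g,n}$ appear in \cite{Vee,GK}. Our lower bound twists by a variation of Hodge structure, in the spirit of Eyssidieux \cite{Eys}.

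\subsection*{Notation} Varieties are complex and quasi-projective, and may be reducible. Coefficients are rational unless stated otherwise, and pullbacks of sheaves are left implicit. We write $h^i$ and $h^i_c$ for the dimensions of $H^i$ and $H^i_c$, and $h^*=\Sigma_ih^i$. A bounded constructible complex $\cF$ lies in $\pD^{\leqslant e}$ if $\dim\operatorname{supp}\cH^q(\cF)\leqslant e-q$ for all $q$. Definable means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$; we use cell decomposition, triangulation and triviality of families as in \cite{vdD}. We abbreviate $\mu(A),\eps(A),\vol(A)$ to $\mu,\eps,\vol$. A \emph{bounded} quantity is one bounded independently of $A$.

\section{Plaques}\label{sec:plaques}

\noindent Until the end of Section~\ref{sec:vanishing}, $A$ is an $r\times m$ integer matrix of rank $r$. None of $X_A$, $\mu$ or $\vol$ changes under the action of $\operatorname{GL}_r(\Z)$. Choosing a reduced basis of the row lattice, we may assume that the rows satisfy
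\begin{equation}\label{eq:reduced} |a^{(1)}|\cdots|a^{(r)}|=O\big(\det(AA^T)^{1/2}\big),\qquad |a^{(j)}|\geqslant\mu. \end{equation}
A \textbf{cover} is a connected finite \'etale cover $\cK'\to\cK$. For a space $Y$ over $\cK$ we write $Y'=Y\times_\cK\cK'$.

\subsection{Betti coordinates} Let $\pi\colon\cK\to S$ be the projection to the moduli space of abelian varieties with symplectic level-$3$ structure. The universal cover of $\cK$ is $\mathfrak{H}_g\times\R^{2g\times m}$, where $\mathfrak H_g$ is the Siegel upper half space. The second factor records the \textbf{Betti coordinates} $\beta$, which express $x_1,\ldots,x_m$ in a basis of the period lattice. The deck group $\Gamma$ consists of pairs $(t,Q)$, with $t\in\Z^{2g\times m}$ and $Q\in\Sp_{2g}(\Z)$ congruent to $1$ modulo $3$. It acts by $\beta\mapsto Q\beta+t$. The preimage of $\ker A$ is given by $\beta A^T\in\Z^{2g\times r}$. We let $\Gamma$ act on $\Z^{2g\times r}$ by
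\begin{equation}\label{eq:action} (t,Q)\cdot z=Qz+tA^T. \end{equation}

Fix a morphism $f\colon X\to\cK$. Choose a semialgebraic triangulation of a projective closure of $X$, compatible with $X$ and with any given finite stratification. For an open simplex $\sigma\subseteq X$ let $U_\sigma\subseteq X$ be its open star. This is contractible, so we may choose a lift of $f|_{U_\sigma}$ to the universal cover. Let $\beta_\sigma\colon U_\sigma\to\R^{2g\times m}$ be its Betti coordinates. A nonempty intersection $U_\sigma\cap U_\tau$ is again a star, so on it the two lifts differ by a single \textbf{transition element} $\gamma_{\tau\sigma}\in\Gamma$.

\begin{lemma}\label{lem:definable} Each $\beta_\sigma$ is definable and has bounded image. \end{lemma}

\begin{proof} By Peterzil--Starchenko \cite{PeS}, the uniformisation of $\cK$ is definable on $\mathfrak F\times[0,1]^{2g\times m}$, where $\mathfrak F$ is a finite union of translates of Siegel's fundamental domain surjecting onto $S$. Choose a definable section $s$ of this restriction. Partition $U_\sigma$ into finitely many cells on which $s\circ f$ is continuous. On each cell, our lift is the translate of $s\circ f$ by a fixed element of $\Gamma$. \end{proof}

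The \textbf{plaque} with \textbf{label} $z\in\Z^{2g\times r}$ over $\sigma$ is
\[ P(\sigma,z)=\{x\in U_\sigma:\beta_\sigma(x)A^T=z\}. \]
We discard empty plaques. The plaques form an open cover of $X_A$, and a nonempty intersection of plaques is a plaque. If $P(\sigma,z)$ meets $P(\tau,z')$ then $z'=\gamma_{\tau\sigma}\cdot z$, so each plaque meets a bounded number of others. Letting $A$ and $z$ take real values, we see that all plaques, for all $A$, belong to a single definable family.

\begin{lemma}\label{lem:count} There are $O(\vol)$ plaques. If $Z\subseteq\R^{2g\times r}$ has empty interior and belongs to a fixed definable family, then $O(\vol/\mu)$ plaques have their label in $Z$. \end{lemma}

\begin{proof} By Lemma~\ref{lem:definable}, the entries in the $j$th column of a label are $O(|a^{(j)}|)$. So by \eqref{eq:reduced} the labels lie in a box with $O(\vol)$ integer points. Forgetting any one coordinate gives a box with $O(\vol/\mu)$ integer points. Now $Z$ is a union of a bounded number of cells, none of them open. On each such cell, forgetting a suitable coordinate is injective. \end{proof}

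\subsection{Sparse subsets} A collection of Zariski closed subsets $E_A\subseteq X_A$ is \textbf{sparse} if $E_A$ meets $O(\vol/\mu)$ plaques, and its intersections with the plaques belong to a definable family independent of $A$. Finite unions of sparse collections are sparse.

\begin{lemma}\label{lem:sparse} The following are sparse:
\begin{enumerate}
\item $Y_A$, for a closed subvariety $Y\subseteq X$ such that $f(Y)$ consists of degenerate points;
\item the union of the components of $Y_A$ of dimension greater than $\dim Y-rg$, for a closed subvariety $Y\subseteq X$;
\item the locus in $X_A$ where $A\circ f$ is not transverse to the zero section, if $X$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof} Put $\varphi=\beta_\sigma A^T$. In each case we describe a set $E\subseteq U_\sigma$, definable uniformly in $A$, which cuts out the given locus on every plaque over $\sigma$. By Lemma~\ref{lem:count} it suffices to check that $\varphi(E)$ has empty interior.

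For (i) take $E=Y\cap U_\sigma$. At a degenerate point, some nontrivial continuous character $J\to\R/\Z$ kills every $x_i$. So there is a nonzero row vector $\xi\in\Z^{2g}$ with $\xi\beta_\sigma\in\Z^m$, and hence $\xi\varphi\in\Z^r$. Thus $\varphi(E)$ lies in a countable union of proper affine subspaces.

For (ii) take the points of $Y\cap U_\sigma$ at which the fibre of $\varphi|_Y$ has local real dimension greater than $2\dim Y-2rg$. The fibre dimension theorem gives $\dim_\R\varphi(E)<2rg$.

For (iii) take the critical points of $\varphi$ and apply Sard's theorem. \end{proof}

\begin{lemma}\label{lem:small} Let $E_A$ be sparse. Let $\cF$ be a constructible complex on a Zariski open subset $X^\circ\subseteq X$, and let $j\colon X^\circ_A\to X_A$ be the inclusion. For every cover of degree $N$, the groups
\[ H^*(E'_A,Rj_*\cF)\qquad\text{and}\qquad H^*_{E'_A}(X'_A,Rj_*\cF) \]
have total dimension $O(N\vol/\mu)$, with implied constant independent of the cover. \end{lemma}

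\begin{proof} Use the Mayer--Vietoris spectral sequence of the open cover by plaques. Only those intersections of plaques which meet $E_A$ contribute, and there are $O(\vol/\mu)$ of these. Over each such intersection $P$ the cover is trivial, so $P$ contributes $N$ copies of the corresponding group computed on $P$.

By triviality of definable families, the closure of $P$ has a triangulation with a bounded number of simplices, compatible with $P$, $E_A$, $X^\circ$ and the strata of $\cF$. The cohomology sheaves of $\cF$ are constant of bounded rank on these simplices. Hence the group computed on $P$ has bounded dimension. \end{proof}

\section{Comparison with covers}\label{sec:covers}

\noindent Fix $f\colon X\to\cK$, a constructible complex $\cF$ on $X$, and a degree $i$. This section is devoted to the following estimate.

\begin{proposition}\label{prop:compare} We have $h^i(X_A,\cF)=O(\vol)$. Moreover, for every cover of degree $N$,
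\[ h^i(X_A,\cF)\leqslant\frac{h^i(X_A',\cF)}{N}+O(\eps\vol), \]
with implied constant independent of the cover. \end{proposition}

\subsection{A bounded cochain complex} Take the triangulation of $X$ compatible with $\cF$. We may represent $\cF$ by a bounded complex of sheaves $F^p$, each constant of finite rank on every open simplex \cite[Theorem~8.1.11]{KS}.

Call a connected open set $W\subseteq X_A$ \textbf{elementary} if there is a simplex $\tau(W)$ such that:
\begin{itemize}
\item $W$ meets $\tau(W)$ and is contained in $U_{\tau(W)}$;
\item for all $p$, the restriction $F^p(U_{\tau(W)})\to F^p(W)$ is an isomorphism, and $H^{>0}(W,F^p)=0$.
\end{itemize}
If $W_1\subseteq W_2$ are elementary, then $\tau(W_1)$ meets $U_{\tau(W_2)}$, so $U_{\tau(W_1)}\subseteq U_{\tau(W_2)}$. The restriction $F^p(W_2)\to F^p(W_1)$ is therefore one of the finitely many maps $F^p(U_{\tau_2})\to F^p(U_{\tau_1})$, which do not depend on $A$.

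\begin{lemma}\label{lem:hypercover} There is a hypercover of $X_A$ by elementary open sets $W_e$, indexed by a simplicial set $I$, such that each $W_e$ lies in a plaque and, for fixed $q$, each plaque meets $W_e$ for a bounded number of $e\in I_q$. \end{lemma}

\begin{proof} Let $U\subseteq X_A$ be a definable open set. Triangulate its closure compatibly with $U$ and with the simplices of $X$. Since $U$ is open in its closure, it is the union of the open stars of its simplices. These stars are elementary, because a sheaf constant on simplices has no higher cohomology on a star, and its sections there are its stalk on the central simplex \cite[Proposition~8.1.4]{KS}. If $U$ varies in a definable family, then by triviality we can choose the triangulations so that the stars are bounded in number and again belong to a definable family.

Apply this to every plaque to obtain $I_0$. Suppose $I$ has been constructed in dimensions less than $q$. Assign to each degenerate $q$-simplex the open set of the simplex from which it comes. Then, for each map $\partial\Delta^q\to I$ with faces $e_0,\ldots,e_q$, cover $W_{e_0}\cap\cdots\cap W_{e_q}$ by elementary sets as above. For each of these sets attach a new $q$-simplex along the given map. The result is a hypercover by construction.

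By induction on $q$, the sets $W_e$ with $e\in I_q$ belong to a definable family independent of $A$, so each map $\partial\Delta^q\to I$ has a bounded number of fillings. If $W_e$ meets a given plaque then so do the sets attached to all faces of $e$. The last assertion follows by induction. \end{proof}

By \cite[Expos\'e~V, \S7]{SGA4}, the cohomology $H^*(X_A,\cF)$ is computed by the total complex
\[ C^k=\bigoplus_{p+q=k}\ \bigoplus_{e\in I_q}F^p(W_e). \]
Fix bases of the spaces $F^p(U_\tau)$. These give a basis of $C^k$, of size $O(\vol)$, which proves the first claim of Proposition~\ref{prop:compare}.

From now on we consider only the degrees $i-1,i,i+1$. The matrix of the differential $\partial$ has a bounded number of nonzero entries in each row and column. They lie in a finite subset of $\Q$ independent of $A$. After multiplying $\partial$ by a fixed integer we may assume that they are integers. View $\partial$ as a weighted graph whose vertices are the basis vectors.

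Pulling back the hypercover gives a complex $C'$ computing $H^*(X'_A,\cF)$. The preimage of each $W_e$ consists of $N$ copies of $W_e$. Hence the graph of $C'$ is an $N$-sheeted covering of the graph of $C$, with the same weights.

\subsection{Short loops} The definition of $\mu(A)$ is designed for the next lemma.

\begin{lemma}\label{lem:loops} There is a constant $c>0$ such that, with $s=\lfloor c\log\mu\rfloor$, the following holds at all but $O(\vol/\sqrt\mu)$ vertices of the graph of $C$: every closed walk of length at most $2s$ based at that vertex lifts to closed walks in every cover. \end{lemma}

\begin{proof} We may assume $\mu>1$. For each $e$ choose a plaque $P(\sigma_e,z_e)$ containing $W_e$. If an edge of the graph joins basis vectors belonging to $e$ and $e'$, then $W_e$ meets $W_{e'}$, and so $z_{e'}=\gamma_{\sigma_{e'}\sigma_e}\cdot z_e$. Thus the monodromy of a closed walk of length at most $2s$ based at $e$ is a product $(t,Q)$ of at most $2s$ transition elements, and it fixes $z_e$. If it is the identity, all lifts of the walk are closed.

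There are finitely many transition elements. So for some constant $M>1$ there are at most $M^s$ such products, and in each of them the rows of $t$ have length at most $M^s$. Choose $c$ so that $M^s\leqslant\sqrt\mu$.

Consider a product $(t,Q)$ other than the identity, acting by \eqref{eq:action}. If $Q=1$, then $t$ has a nonzero row of length less than $\mu$, so $tA^T\neq0$ and no label is fixed. If $Q\neq1$, the fixed labels lie in a proper affine subspace, and by Lemma~\ref{lem:count} they account for $O(\vol/\mu)$ plaques. Summing over the products gives $O(\vol/\sqrt\mu)$ plaques, each of which accounts for a bounded number of vertices. \end{proof}

\subsection{Proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}] By the first claim we may assume that $\mu$ is large, so that $s\geqslant2$. Let $\Delta=\partial\partial^T+\partial^T\partial$ be the Laplacian on $C^i$, and let $\Delta'$ be the Laplacian on $C'^{\,i}$. These are positive semidefinite integer matrices, whose kernels have dimensions $h^i(X_A,\cF)$ and $h^i(X_A',\cF)$. Their norms are at most some constant $R\geqslant2$, independent of $A$ and of the cover.

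A diagonal entry of $(1-\Delta/R)^s$ lies in $[0,1]$, and is a weighted sum over closed walks of length at most $2s$. The same holds for $\Delta'$. At the vertices given by Lemma~\ref{lem:loops}, the entry for $\Delta$ equals each of the $N$ entries for $\Delta'$ lying above it. Therefore
\begin{equation}\label{eq:trace} h^i(X_A,\cF)\leqslant\operatorname{tr}(1-\Delta/R)^s\leqslant\frac1N\operatorname{tr}(1-\Delta'/R)^s+O(\vol/\sqrt\mu). \end{equation}

Let $D=\dim C'^{\,i}=O(N\vol)$. The product of the nonzero eigenvalues of $\Delta'$ is a positive integer. So if $\nu$ of them lie in $(0,s^{-1/2}]$, then $s^{-\nu/2}R^D\geqslant1$, that is, $\nu\leqslant2D\log R/\log s$. Each larger eigenvalue contributes at most $\exp(-\sqrt s/R)$ to the trace. Hence
\[ \operatorname{tr}(1-\Delta'/R)^s\leqslant h^i(X'_A,\cF)+D\left(\frac{2\log R}{\log s}+\exp(-\sqrt s/R)\right). \]
Since $1/\log s=O(\eps)$, substituting into \eqref{eq:trace} gives the result. \end{proof}

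\section{Generic vanishing}\label{sec:vanishing}

\noindent To exploit Proposition~\ref{prop:compare} we need covers with little cohomology. They are supplied by:

\begin{proposition}\label{prop:deep} Let $\cF\in\pD^{\leqslant0}(\cK)$ and $\eta>0$. There is a cover, of some degree $N$, such that $h^i(\cK',\cF)\leqslant\eta N$ and $h^i_c(\cK',\cF)\leqslant\eta N$ for all $i>0$. \end{proposition}

\subsection{The base} For a prime $p\geqslant5$ let $S_\ell\to S$ be the moduli space with symplectic level-$3p^\ell$ structure, and let $N_\ell$ be its degree. Let $\Pi_\ell$ be the kernel of $\Sp_{2g}(\Z_p)\to\Sp_{2g}(\Z/p^\ell)$. We quote two results.

\begin{enumerate}[label=(\alph*)]
\item If $F$ is a constructible sheaf of $\F_p$-vector spaces on $S_1$, then $\varinjlim_\ell H^i_c(S_\ell,F)=0$ for $i>\dim\operatorname{supp}F$. This is \cite[Example~3.6 and Corollary~3.7]{Rei}, applied after pushing $F$ forward to level $p$ and extending by zero to a toroidal compactification.
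\item If $M$ is a finitely generated $\F_p[[\Pi_1]]$-module, its $\Pi_\ell$-coinvariants have dimension $(\rk M+o(1))[\Pi_1:\Pi_\ell]$. Here the rank is taken over the skew field of fractions. This theorem is due to Harris; see \cite[Theorem~2.1]{BLLS}.
\end{enumerate}

\begin{lemma}\label{lem:base} Let $u\colon T\to S$ be the inclusion of a smooth connected locally closed subvariety, and let $G$ be a local system on $T$. If $p$ is sufficiently large and $i>\dim T$, then $h^i_c(S_\ell,u_!G)$ and $h^i(S_\ell,u_!G)$ are $o(N_\ell)$ as $\ell\to\infty$. \end{lemma}

\begin{proof} Write $T_\ell=T\times_SS_\ell$. Since $\pi_1(T)$ is finitely generated, $G$ contains a $\Z_{(p)}$-lattice for all large $p$. Let $\overline G$ be its reduction modulo $p$, so that $h^i_c(T_\ell,G)\leqslant h^i_c(T_\ell,\overline G)$.

A triangulation of $T_1$ by finitely many open simplices gives a finite complex $M_\bullet$ of finitely generated free $\F_p[[\Pi_1]]$-modules, whose $\Pi_\ell$-coinvariants compute the dual of $H^*_c(T_\ell,\overline G)$. Passing to the limit, $H_i(M_\bullet)$ is dual to $\varinjlim H^i_c(T_\ell,\overline G)$, which vanishes by (a). Applying (b) to the cokernels of the differentials and using additivity of rank, we find $h^i_c(T_\ell,\overline G)=o(N_\ell)$. This settles the compactly supported case.

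It remains to show that $h^i$ and $h^i_c$ differ by $o(N_\ell)$. Choose a normal crossings compactification $\overline T$ of $T$ mapping to the Satake compactification of $S$. We can arrange that the preimage $T^+$ of $S$ is the complement of a union of boundary components. Write $j\colon T\to T^+$ and $w\colon T^+\to\overline T$ for the inclusions, and $G_\ell$ for the pushforward to $T$ of $G|_{T_\ell}$. Since $T^+\to S$ is proper, the two groups are the cohomology of $Rw_*j_!G_\ell$ and of $w_!j_!G_\ell$. These complexes agree on $T^+$, and are constructible for a stratification independent of $\ell$. So it suffices to show that the stalk of $Rw_*j_!G_\ell$ at each $x\notin T^+$ has dimension $o(N_\ell)$.

If $x$ lies on a boundary component meeting $T^+$, this stalk vanishes. Otherwise it is $H^*(\Z^a,G_\ell)$, where $\Z^a$ is generated by loops around the $a\geqslant1$ boundary branches through $x$. Such a loop has infinite order in $\Sp_{2g}(\Z)$: otherwise it would be trivial, thanks to the level structure, and the map to $S$ would extend across the general point of the branch. Hence its order $o_\ell$ modulo $p^\ell$ tends to infinity. Its invariants and coinvariants on $G_\ell$ have dimension at most $\rk(G)N_\ell/o_\ell$. The Hochschild--Serre spectral sequence now gives the required bound. \end{proof}

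\subsection{The fibres} The generic vanishing theorem of \cite{KW} (see also \cite{BSS}) states that for a perverse sheaf $\cF$ on an abelian variety $J$, we have $H^i(J,\cF\otimes\C_\chi)=0$ for all $i\neq0$ and all characters $\chi$ of $\pi_1(J)$ outside a proper Zariski closed set.

Let $F$ be a constructible sheaf on $J$, and let $[M]$ denote multiplication by $M$. Then $H^j(J,[M]^*F)\otimes\C$ is the sum of the groups $H^j(J,F\otimes\C_\chi)$ over $\chi^M=1$, and their dimensions are bounded independently of $\chi$. A proper closed set contains $O(M^{2\dim J-1})$ such characters. Since $F\in\pD^{\leqslant\dim\operatorname{supp}F}$, we obtain
\begin{equation}\label{eq:fibre} h^j(J,[M]^*F)=O(M^{2\dim J-1})\qquad\text{for } j>\dim\operatorname{supp}F. \end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:deep}] Stratify $\cK$ compatibly with $\cF$, and stratify $S$ by smooth connected subvarieties $u\colon T\to S$, so that the stratified map $\pi$ is topologically locally trivial over each $T$. Then for every $M$, the sheaves
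\[ G_{T,q,j}=R^j\pi_*\big([M]^*\cH^q(\cF)\big)\big|_T \]
are local systems. Let $\cK'=\cK\times_SS_\ell$, mapped to $\cK$ by the projection followed by $[M]$. This is a cover of degree $N=M^{2gm}N_\ell$. The hypercohomology and Leray spectral sequences give
\[ h^i(\cK',\cF)\leqslant\sum_{T,q,j}h^{i-q-j}(S_\ell,u_!G_{T,q,j}), \]
and likewise with compact supports.

Over a point of $T$, the support of $\cH^q(\cF)$ has dimension at most $-q-\dim T$. So if $j>-q-\dim T$, then $G_{T,q,j}$ has rank $O(M^{2gm-1})$ by \eqref{eq:fibre}. Using a fixed triangulation of $S$, we see that the corresponding term is $O(N/M)$, uniformly in $p$ and $\ell$. Fix $M$ so large that these terms sum to at most $\eta N/2$.

For $i>0$, the remaining terms have $i-q-j>\dim T$. Choose $p$ so that Lemma~\ref{lem:base} applies to all the $G_{T,q,j}$, and then take $\ell$ large. \end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem~\ref{thmZ}] By Proposition~\ref{prop:compare}, it suffices to find for each $A$ a single cover with $h^i(X'_A,\cF)=O(N\vol/\mu)$. Write $\cF_A=\cF|_{X_A}$.

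(i) Locally $X_A$ is cut out of $X$ by $rg$ equations. Each equation lowers perverse degrees by at most one \cite[4.1.10]{BBD}, so $\cF_A\in\pD^{\geqslant-rg}$. Its Verdier dual $\mathbb D\cF_A$ lies in $\pD^{\leqslant rg}$, and so does $f_!\mathbb D\cF_A$ because $f$ is quasi-finite. By duality
\[ h^i(X'_A,\cF)=h_c^{-i}(\cK',f_!\mathbb D\cF_A). \]
Since $-i>rg$, Proposition~\ref{prop:deep} makes this an arbitrarily small multiple of $N$.

(ii) Let $f$ be affine away from the closed set $B$ of degenerate points. By Zariski's main theorem, $X$ is open in a variety $X^+$ finite over $\cK$. Let $j\colon X_A\to X_A^+$ be the inclusion. Let $Y^q$ be the closure in $X^+$ of the support of $\cH^q(\cF)$, so that $\dim Y^q\leqslant-q$. Define $E_A\subseteq X^+_A$ to be the union of the preimage of $B$ with the components of each $Y^q_A$ of dimension greater than $\dim Y^q-rg$. It is sparse by Lemma~\ref{lem:sparse}, applied to $X^+$.

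Let $w\colon X_A^+\setminus E_A\to X^+_A$ be the inclusion. Away from $E_A$ the complex $\cF_A$ lies in $\pD^{\leqslant-rg}$, and the morphism $j$ is affine. By Artin vanishing \cite[4.1.1]{BBD}, the first term of the triangle
\[ w_!w^*Rj_*\cF_A\longrightarrow Rj_*\cF_A\longrightarrow(Rj_*\cF_A)|_{E_A}\longrightarrow \]
lies in $\pD^{\leqslant-rg}$. So does its pushforward along the finite map to $\cK$. By Proposition~\ref{prop:deep}, there is a cover on which its cohomology in degrees $i>-rg$ has dimension at most $N\vol/\mu$. On the same cover the third term contributes $O(N\vol/\mu)$, by Lemma~\ref{lem:small}. The middle term computes $H^*(X'_A,\cF)$. \end{proof}

\section{Double ramification loci}\label{sec:DR}

\noindent We return to the notation of the introduction. Let $X$ be the moduli space of smooth $n$-marked curves with symplectic level-$3$ structure. It is a smooth connected variety, and $\cM_{g,n}=[X/H]$ with $H=\Sp_{2g}(\F_3)$. Fix a basis of $L$ and put $m=\rk L$. The line bundles $\cL_a$, for $a$ in this basis, define
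\[ f\colon X\to\cK. \]
Writing the rows of $A$ in this basis gives an $r\times m$ matrix, which we also call $A$. This changes $\vol(A)$ and $\mu(A)$ by bounded factors only. We then have
\[ \DR^r_{g,n}(A)=[X_A/H]. \]

\subsection{The Abel--Jacobi map} We check the hypotheses of Theorem~\ref{thmZ}.

\begin{proposition}\label{prop:affine} The morphism $f$ is quasi-finite, and is affine over the complement of a Zariski closed set of degenerate points. \end{proposition}

\begin{proof} If $g=1$ then $f$ is an open immersion. If $g\geqslant2$, then by Torelli we may fix $C$ when checking quasi-finiteness. In the untwisted case, the difference map $C\times C\to\operatorname{Jac}C$ has finite fibres away from the diagonal. In the twisted case, the map $p\mapsto\OO_C((2g-2)p)\otimes\omega_C^{-1}$ is finite. So $f$ is quasi-finite.

Let $X^\ct\supseteq X$ be the coarse moduli space of stable curves of compact type with level structure. Twisting $\cL_a$ to have degree zero on every component extends $f$ to a proper morphism $\bar f\colon X^\ct\to\cK$. We write $\equiv$ for equality of $\Q$-divisor classes modulo pullbacks from $\cK$.

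The boundary divisors $\delta_{h,I}$ parametrise curves with a node, one side of which has genus $h$ and carries the markings $I$. In the sums below each divisor occurs once. Put $e=2g-2+n$ and $e_{h,I}=2h-1+|I|$. The integers $e_{h,I}$ attached to the two sides of a node are positive and sum to $e$. For $a\in L$ set $c_i=a_i+k$. Hain's formula \cite{Hai} for the pullback of the theta class along $\cL_a$ gives
\begin{equation}\label{eq:hain} \sum_ic_i^2\psi_i-k^2\kappa_1\equiv\sum_{h,I}\big(\Sigma_{i\in I}c_i-ke_{h,I}\big)^2\delta_{h,I}. \end{equation}
By homogeneity this holds for all $a\in L\otimes\Q$. Put $\psi=\Sigma_i\psi_i$ and $\delta=\Sigma\,\delta_{h,I}$. Mumford's relation $\kappa_1=12\lambda+\psi-\delta$ gives $\kappa_1\equiv\psi-\delta$.

In the untwisted case, summing \eqref{eq:hain} over all differences of two standard basis vectors gives
\[ (n-1)\psi\equiv\sum_{h,I}|I|(n-|I|)\,\delta_{h,I}. \]
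A coefficient is positive unless one side is unmarked. We call these divisors exceptional.

In the twisted case, take $k=1$ and let $c$ be $e$ times a standard basis vector. Summing over the basis vectors gives
\[ (e^2-n)\psi\equiv\sum_{h,I}\Big(|I|\big((e-e_{h,I})^2-1\big)+(n-|I|)\big(e_{h,I}^2-1\big)\Big)\delta_{h,I}. \]
Now $e_{h,I}=1$ only for $(h,|I|)=(1,0)$ or $(0,2)$. Since $g\geqslant2$, a coefficient is positive unless one side is an unmarked elliptic tail. In this case we call only that divisor exceptional.

In both cases, on an exceptional divisor all the extended line bundles are trivial on the unmarked side, which has positive genus. So the image $B\subseteq\cK$ of the exceptional divisors is a closed set of degenerate points.

On the moduli space of stable curves $\kappa_1$ is ample and $\psi$ is nef \cite[Chapter~XIV]{ACG}. Hence $\kappa_1+t\psi\equiv(1+t)\psi-\delta$ is $\bar f$-ample for $t\geqslant0$. For large $t$, the formulae above represent it over $\cK\setminus B$ by an effective divisor whose support is the whole boundary. The complement of such a divisor is affine over $\cK\setminus B$. \end{proof}

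\subsection{Proof}

\begin{proof}[Proof of Theorem~\ref{thmX}] Apply Theorem~\ref{thmZ} to $\cF=\Q[3g-3+n]$. This gives $b_i(X_A)=O(\eps\vol)$ for $i\neq d$. The cohomology of $\DR^r_{g,n}(A)$ is the $H$-invariant part of that of $X_A$, so the first estimate follows. Consequently
\[ (-1)^db_d(\DR^r_{g,n}(A))=\chi(X_A/H)+O(\eps\vol)=\frac1{|H|}\sum_{h\in H}\chi(X_A^h)+O(\eps\vol). \]
The term $h=1$ is the orbifold Euler characteristic.

If $h\neq1$, a point of $X^h$ is a marked curve with an automorphism acting nontrivially on its Jacobian. This automorphism fixes every $\cL_a$, so $f(X^h)$ consists of degenerate points. Lemmas~\ref{lem:sparse} and~\ref{lem:small} then give $\chi(X^h_A)=O(\vol/\mu)$. \end{proof}

\section{The middle Betti number}\label{sec:middle}

\noindent Throughout this section $d\geqslant0$. Let $V$ be an $r$-plane in $L\otimes\R$, spanned by the rows of a real matrix $A$. We define $\Omega$ to be the set of those $V$ for which the locally defined map $\beta A^T$ is a submersion at some point of $X$. At a given point this is a Zariski open condition on $V$, so $\Omega$ is Zariski open. By analyticity, if $V\in\Omega$ then the map is a submersion on a dense open subset of $X$.

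\subsection{Nondegenerate row spaces}

\begin{lemma}\label{lem:omega} The set $\Omega$ contains the row space of every $r\times n$ matrix with rows in $L$ whose $r\times r$ minors are all nonzero. In particular it is nonempty. If $g=1$ or $r=1$, it is the whole Grassmannian. \end{lemma}

\begin{proof} For $g=1$ the map $f$ is an open immersion and there is nothing to prove, so let $g\geqslant2$. Matrices as in the statement exist, because any $r\leqslant m$ coordinates are independent on $L$. Let $A$ be one of them.

It defines a section of the power $J^r$ of the Jacobian over $X$. The monodromy is Zariski dense in $\Sp_{2g}$. Hence, even after a finite base change, the nonzero quotients of $J^r$ by abelian subschemes are the powers $J^s$, with section given by a matrix $A'$ of $s$ independent integer combinations of the rows of $A$. None of these sections is torsion. In this situation Gao's criterion \cite[Theorem~1.1]{Gao} says that $\beta A^T$ is generically a submersion provided that, for each such quotient, the image of $X$ in the universal abelian variety of dimension $sg$ has dimension at least $sg$. That image has dimension $3g-3+\rho$, where $\rho$ is the generic rank of the map $C^n\to J^s$ given by $A'$.

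The image of the differential of this map is spanned by the tensors $a'_i\otimes\phi(p_i)$, where $a_i'$ is the $i$th column of $A'$ and $\phi$ is the canonical map. Suppose $I_1,\ldots,I_g$ are disjoint sets of columns, each linearly independent. Choose $q_1,\ldots,q_g\in C$ with independent canonical images, and specialise $p_i$ to $q_l$ for $i\in I_l$. This shows $\rho\geqslant\Sigma_l|I_l|$. The matroid union theorem \cite[Chapter~42]{Schr} computes the maximum of this sum, and gives
\[ \rho\geqslant\min_{I\subseteq\{1,\ldots,n\}}\big(n-|I|+g\rk(I)\big), \]
where $\rk(I)$ is the rank of the columns of $A'$ indexed by $I$.

If $\rk(I)=s$, the term is at least $sg$. If $\rk(I)<s$, the corresponding columns of $A$ have rank at most $\rk(I)+r-s<r$. Any $r$ columns of $A$ are independent, so $|I|\leqslant\rk(I)+r-s$ and the term is at least $n-r+s$. Since
\[ 3g-3+n-r+s=sg+d+(r-s)(g-1)\geqslant sg, \]
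the criterion is satisfied.

Finally let $r=1$, and let $a\in L\otimes\R$ be any nonzero vector. By summing groups of entries we can turn $a$ into a nonzero real multiple of either $(2g-2)$ or $(1,-1)$. These two vectors are covered by what we have just proved. Put each group of two or more markings on a fixed rational tail. This gives a locus of curves of compact type on which $\beta a^T$ is somewhere a submersion. Betti coordinates are real analytic on the smooth moduli stack of curves of compact type, so $\beta a^T$ is also a submersion at nearby points of $X$. \end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem~\ref{thmY}] The upper bound is contained in Proposition~\ref{prop:compare}. For the lower bound we estimate an intersection number in two ways.

We first apply the Kodaira--Parshin construction. Choose a characteristic subgroup of finite index in the fundamental group of the punctured surface, containing none of the simple loops around the punctures. It assigns to each marked curve a Galois cover branched exactly at the markings. This has genus $g'\geqslant2$, so it determines the marked curve up to finite ambiguity. These covers form a family over a connected finite \'etale cover $Y\to X$. Enlarging $Y$, we may give their Jacobians $\cB\to Y$ a level-$3$ structure. The classifying map $\iota$ of $\cB$ is then quasi-finite.

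Let $Z\subseteq Y_A$ be the open set on which the defining equations are transverse. It is smooth of pure dimension $d$, and its complement is sparse. Theorem~\ref{thmZ} applies to $Y\to\cK$ and to the shift of any fixed local system $G$ on $Y$. Combining it with Lemma~\ref{lem:small} and the identity $\chi(Y_A,G)=\rk(G)\chi(Y_A)$, we get
\begin{equation}\label{eq:total} h^*(Z,G)\leqslant\rk(G)\,|\chi(Y_A)|+O(\eps\vol). \end{equation}
Choose a smooth projective compactification $\overline Z$ on which $\iota$ extends to a map to the Satake compactification. The Hodge line bundle extends to an ample line bundle there, and its metric has logarithmic singularities \cite[Chapter~V]{FC}. Its pullback $\lambda$ is nef and big on every component of $\overline Z$. We estimate the degree $(\lambda^d)$.

\emph{Upper estimate.} By Kawamata--Viehweg vanishing, $\Phi(l)=h^0(\overline Z,\omega_{\overline Z}\otimes\lambda^l)$ agrees for $l\geqslant1$ with a polynomial of leading term $(\lambda^d)l^d/d!$. Taking the $d$th finite difference gives
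\[ (\lambda^d)\leqslant2^d\max\{\Phi(1),\ldots,\Phi(d+1)\}. \]
A section of $\omega_{\overline Z}\otimes\lambda^l$ defines a holomorphic form of top degree on the fibre power $\cB^l|_Z$. This form is square integrable, since the metric grows only logarithmically. It therefore extends to a smooth compactification, and such forms inject into $H^*(\cB^l|_Z,\C)$ by \cite[3.2.13]{Del}. So $\Phi(l)\leqslant h^*(\cB^l|_Z)$. Now apply the Leray spectral sequence, and \eqref{eq:total} for the cohomology local systems of $\cB^l\to Y$ with $l\leqslant d+1$. We obtain
\begin{equation}\label{eq:upper} (\lambda^d)=O\big(|\chi(Y_A)|+\eps\vol\big). \end{equation}

\emph{Lower estimate.} Represent the Hodge class on the Satake compactification by a multiple of a Fubini--Study form, and let $\alpha$ be its pullback to $Y$. Then $(\lambda^d)=\int_Z\alpha^d$. For an $r$-plane $V\subseteq\R^m$, let $\beta_V$ be the map to $V^{2g}$ obtained by projecting the rows of $\beta$ orthogonally to $V$.

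Given $V_0\in\Omega$, choose $y\in Y$ at which $\iota$ is an immersion and $\beta_{V_0}$ is a submersion. By the implicit function theorem there are a neighbourhood $U$ of $y$ and $\eta>0$ such that the following holds for all $V$ near $V_0$. The map $\beta_V|_U$ is a submersion, and each of its fibres over the ball of radius $\eta$ around $\beta_V(y)$ has $\alpha^d$-volume at least $\eta$.

Suppose $V$ is the row space of $A$, and let $\Lambda^*\subseteq V$ be the dual of the row lattice. The fibres of $\beta_V|_U$ over $(\Lambda^*)^{2g}$ are disjoint open subsets of $Z$. This lattice has covolume $1/\vol$, and by \eqref{eq:reduced} it has a basis of vectors of length $O(1/\mu)$. For large $\mu$, its number of points in the ball is therefore at least a positive constant times $\vol$. Covering $\Omega_0$ by finitely many neighbourhoods of planes $V_0$, we find $c_0>0$ with
\[ (\lambda^d)\geqslant c_0\vol. \]

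Comparing with \eqref{eq:upper}, we see that $|\chi(Y_A)|$ is at least a positive constant times $\vol$ once $\mu$ is large. But $\chi(Y_A)$ is a fixed multiple of $\chi_\orb(\DR^r_{g,n}(A))$. Theorem~\ref{thmX} and Lemma~\ref{lem:omega} complete the proof. \end{proof}

\begin{corollary}\label{cor:density} Let $\eta>0$. Among the $r\times n$ matrices of rank $r$ with rows in $L$ and entries at most $T$ in absolute value, the proportion satisfying
\[ \sum_{i\neq d}b_i(\DR^r_{g,n}(A))<\eta\, b_d(\DR^r_{g,n}(A)) \]
tends to $1$ as $T\to\infty$. If $r=1$ or $g=1$, the inequality holds whenever $\mu(A)$ is sufficiently large. \end{corollary}

\begin{proof} The complement of $\Omega$ is closed of measure zero. So for a suitable compact $\Omega_0$, an arbitrarily small limiting proportion of matrices have row space outside $\Omega_0$. If $\mu(A)\leqslant R$, then either $A$ satisfies one of finitely many nontrivial linear conditions, or $A/T$ lies within $O(R/T)$ of a matrix of smaller rank. For fixed $R$ both have limiting proportion zero. Now combine Theorems~\ref{thmX} and~\ref{thmY}. \end{proof}

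\subsection{The leading term} We finish by making the middle Betti number explicit in two untwisted cases. Here $A$ is once again the original $r\times n$ matrix.

\begin{proposition}\label{prop:explicit} Formulae \eqref{eq:rankone} and \eqref{eq:genusone} hold as $\mu\to\infty$. \end{proposition}

\begin{proof} Both right-hand sides are comparable to $\vol$. By Theorem~\ref{thmX} it suffices to prove the same asymptotics for $(-1)^d\chi_\orb$.

In genus one we use \cite[Theorem~Y and Proposition~2.10]{BN}. These express $(-1)^{n-r}\chi_\orb$ as $(n-1)!/(12(r+1)!)$ times the sum of the squares of the $r\times r$ minors of $A$, plus a fixed linear combination of further squares. The first sum is $\det(AA^T)$, by Cauchy--Binet. Each further term is the square of the greatest common divisor of the $l\times l$ minors of a matrix obtained by summing columns of $A$, for some $l<r$. By \eqref{eq:reduced} such a term is $O(\det(AA^T)/\mu^2)$. This proves \eqref{eq:genusone}.

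In rank one, put $\cS(t)=\sinh(t/2)/(t/2)$. Formula \eqref{eq:rankone} follows by taking the part of degree $2g$ in $a$ of the identity
\begin{equation}\label{eq:chi} \chi_\orb(\DR_{g,n}(a))=(-1)^d\,d!\;[t^{2g}]\,\frac{\prod_i\cS(a_it)}{\cS(t)^2}. \end{equation}
We claim no novelty for this Euler characteristic (see \cite{CGMSS}), but give a short derivation for large $\mu(a)$. In this range no proper nonempty subset of the $a_i$ sums to zero. So every cover of $\mathbb P^1$ is connected if its profiles over $0$ and $\infty$ are the positive and negative parts $a^\pm$ of $a$.

The locus $\DR_{g,n}(a)$ parametrises such covers of genus $g$, up to scaling. Stratify it by the number $l$ of branch points in $\C^*$. Each stratum is finite \'etale over $[\cM_{0,l+2}/S_l]$, whose orbifold Euler characteristic is $(-1)^{l-1}/l$. By the formulae of Frobenius and Jucys, the degree is
\[ \frac{1}{\prod_i|a_i|}\sum_\nu\chi^\nu(a^+)\chi^\nu(a^-)\,[u^{d+1}]\Big(\prod_{\square\in\nu}(1+u\,c(\square))-1\Big)^l. \]
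Here $\nu$ runs over partitions of the degree of the cover, $\chi^\nu$ is the irreducible character, and $c(\square)$ is the content of a box. Summing over $l$ produces a logarithm, and so
\[ \chi_\orb(\DR_{g,n}(a))=(-1)^d\,d!\;[t^{d+1}]\ \frac1{\prod_i|a_i|}\sum_\nu\chi^\nu(a^+)\chi^\nu(a^-)\sum_{\square\in\nu}e^{tc(\square)}. \]
Write $\varsigma(t)=t\cS(t)$. The operator $\mathcal E_0(t)$ of \cite[Section~2]{OP} has eigenvalues $\varsigma(t)\Sigma_\square e^{tc(\square)}+1/\varsigma(t)$. Its commutation relations evaluate the series following $[t^{d+1}]$ as
\[ \frac{1}{\varsigma(t)^2}\prod_i\frac{\varsigma(|a_i|t)}{|a_i|}=t^{n-2}\,\frac{\prod_i\cS(a_it)}{\cS(t)^2}. \]
Since $d+1=2g+n-2$, this is \eqref{eq:chi}. \end{proof}

\end{document}
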